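\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tN}{\widetilde N}
\newcommand{\tM}{\widetilde M}
\newcommand{\hA}{\widehat A}

\begin{document}

\title[Flexibility and rigidity of commuting transformations]{Flexibility and rigidity of commuting transformations with a common unstable bundle}
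\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Commuting hyperbolic transformations are expected either to have a rank one factor or to be algebraic. We show that this alternative fails for $\Z^k$-actions on hyperbolic attractors as soon as there are two unstable directions. In fact, every norm that is the entropy function of a smooth $\Z^k$-action is the entropy function of a mixing measure on such an attractor. The alternative also fails for SRB measures and for hyperbolic volumes. With one unstable direction it holds, even on a Banach space: the maps share an iterate, or they are affine maps of a solenoid and the entropy is the logarithm of a Pisot number.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

When several transformations commute, the entropies of their compositions form a function on $\Z^k$, and smoothness puts strong restrictions on this function. Hu \cite{Hu} proved that it is sub-additive for commuting $C^2$ diffeomorphisms. Brown, Rodriguez Hertz and Wang \cite{BRW} decomposed it along the coarse Lyapunov foliations. By their formula, the entropy function of an ergodic measure always has the form
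\begin{equation}\label{eq:form}
n\longmapsto |L_1(n)|+\cdots+|L_m(n)|
\end{equation}
with linear forms $L_i$.

Much of smooth ergodic theory has been carried over to dissipative systems in infinite dimensions; see, for instance, Lian and Young \cite{LY} and Blumenthal and Young \cite{BY}. In this setting Luo and Zhao \cite{LZ} established Hu's inequality. They also showed that $h_\mu(fg)=h_\mu(f)+h_\mu(g)$ when $f$ and $g$ are hyperbolic and have the same unstable bundle.

These results leave open what such commuting maps can be, and which entropies they can have. There are two classical sources of examples. The first consists of products and, more generally, actions with a factor generated by a single map. The second consists of algebraic actions, whose entropies are logarithms of algebraic numbers. The guiding expectation of higher rank rigidity is that there are no others. For Anosov actions this is the Katok--Spatzier conjecture, proved on tori and nilmanifolds by Rodriguez Hertz and Wang \cite{RW}. For $\Z^k$-actions on $(k+1)$-manifolds whose entropy function is a norm, Katok and Rodriguez Hertz \cite{KR}, building on \cite{KKR}, proved that the action is measurably algebraic.

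For $\R^k$-actions, Vinhage \cite{Vi} disproved the conjecture by changing time in a product of Anosov flows; see also \cite{MS}. This does not give discrete hyperbolic examples, since the restriction to $\Z^k$ has zero exponents along the $\R^k$-orbits. Moreover, Damjanovi\'c and Zhang \cite{DZ} recently showed that rank one factors are stable for a large class of Anosov $\Z^k$-actions.

The purpose of this paper is to test the expectation for $\Z^k$-actions on hyperbolic attractors, which are the dissipative counterpart of Anosov actions. The answer depends on the unstable dimension. From unstable dimension two on, there is a third family of examples. They are mixing as $\Z^k$-actions, and so have no rank one factor, yet they realize every norm of the form \eqref{eq:form}. The same construction gives non-algebraic SRB measures and hyperbolic volumes. It also shows that the Katok--Spatzier conjecture for $\Z^2$ implies a statement about a single Anosov diffeomorphism which Hirsch \cite{Hi} proved under a topological assumption. In unstable dimension one we prove the expected classification, on any Banach space. Earlier work on commuting maps of basic sets, such as \cite{Fi,RV}, concerns generic maps.

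The main obstacle in the first part is that a discrete action has no time changes. We replace them by a change of the manifold: we unwrap a product along invariant cohomology classes and glue it back using the dynamics. This is a higher rank form of the passage between different cross sections of a flow \cite{Fr}, combined with Vinhage's idea of coupling the factors. Mixing is proved by Coud\`ene's version of the Hopf argument \cite{Co}. The second part starts from the dense group of multipliers at a common fixed point, as in the study of commuting rational maps \cite{Er}, and ends with Pisot's theorem, as in the spectral theory of tilings \cite{So}. The difficulty in between is that no global model is given in advance. We build one from a counting argument for stable holonomies.

The statements are in Section \ref{S2}. Section \ref{S3} constructs the twisted products, and Section \ref{S4} proves that they are mixing and computes their entropy. Section \ref{S5} supplies the building blocks. The flexibility results are proved in Section \ref{S6}, and the classification in Section \ref{S7}.

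\section{\textbf{Preliminaries and statements}}\label{S2}

Let $V$ be a closed manifold or an open subset of a Banach space, and let $f:V\to V$ be an injective $C^2$ map. An infinite compact set $A$ with $f(A)=A$ is a \textbf{basic set} of $f$ if the following conditions hold:
\begin{enumerate}
\item[(H1)] there is a continuous invariant splitting $E^u\oplus E^s$ over $A$, with $\dim E^u<\infty$, such that $Df$ uniformly expands $E^u$ and uniformly contracts $E^s$;
\item[(H2)] $A$ is locally maximal and $f|_A$ is topologically mixing.
\end{enumerate}
A basic set that uniformly attracts a neighborhood is a \textbf{hyperbolic attractor}. Invariant manifolds and shadowing are available in Banach spaces as well (see, e.g., \cite{SW}), so $(A,f)$ is a mixing Smale space in the sense of \cite[Chapter 7]{Ru}.

Commuting homeomorphisms $f_1,\dots,f_k$ of $A$ generate the action $\alpha(n)=f_1^{n_1}\cdots f_k^{n_k}$. The \textbf{entropy function} of an invariant probability measure $\mu$ is $n\mapsto h_\mu(\alpha(n))$. The measure is \textbf{hyperbolic} if some $\alpha(n)$ has no zero Lyapunov exponent. It is \textbf{mixing} if
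$$\mu(\alpha(n)E\cap E')\to\mu(E)\mu(E')\quad\text{as } n\to\infty \text{ in }\Z^k$$
for all measurable sets $E,E'$.

A \textbf{rank one factor} is a nontrivial factor on which a finite index subgroup acts through a single transformation or a single flow. If $k\ge2$, such a factor has a sequence $n_j\to\infty$ along which $\alpha(n_j)$ tends to the identity. Hence a mixing action has no measurable rank one factor. If $\mu$ has full support, it has no continuous one either.

We call an action \textbf{algebraic} if it is an affine action, with Haar measure, on an infranilmanifold or on a solenoid. Here a solenoid is a finite dimensional compact connected abelian group, so tori are included. The entropies of an algebraic action are logarithms of algebraic numbers \cite{Bo,LW}.

The first theorem says that, even for mixing actions on hyperbolic attractors, \eqref{eq:form} is the only restriction on a norm that is to be an entropy function.

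\begin{maintheorem}\label{A}
Let $k\ge2$, and let $L_1,\dots,L_m$ be nonzero linear forms on $\R^k$ such that $\sum_i|L_i|$ is a norm. Then there are commuting $C^\infty$ diffeomorphisms $f_1,\dots,f_k$ of a closed connected manifold of dimension $2m$, and a set $A$, with the following properties:
\begin{enumerate}
\item[(1)] $A$ is a hyperbolic attractor of every $f_j$, the bundles $E^s$ and $E^u$ do not depend on $j$, and $\dim E^u=m$;
\item[(2)] there is a mixing measure $\mu$ with support $A$ such that
$$h_\mu(\alpha(n))=|L_1(n)|+\cdots+|L_m(n)|\quad\text{for every } n\in\Z^k;$$
\item[(3)] for the same action, statement (2) holds for all $L_1',\dots,L_m'$ sufficiently close to $L_1,\dots,L_m$.
\end{enumerate}
\end{maintheorem}

Rigidity is not restored by restricting to the natural measures.

\begin{maintheorem}\label{B}
Let $k\ge2$. Each of the following classes contains a mixing $C^\infty$ action of $\Z^k$ whose entropy function is a norm, and which is not measurably isomorphic to an algebraic action:
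\begin{enumerate}
\item[(1)] actions on a closed $2k$-manifold, with the SRB measure of a common hyperbolic attractor of the generators;
\item[(2)] actions on a closed $(2k+2)$-manifold, with a hyperbolic invariant smooth volume.
\end{enumerate}
\end{maintheorem}

\begin{remark}
For $k=2$, the dimension $4$ in (1) is the lowest possible by \cite{KR}. The attractors also occur in infinite dimensions. If $M$ is the manifold, then $M\times\ell^2$ is diffeomorphic to a tubular neighborhood of $M$ in $\ell^2$, and one multiplies each $f_j$ by the same compact injective linear contraction. This gives commuting injective maps with compact injective derivatives and a common unstable bundle, as studied in \cite{LZ}, on an open subset of Hilbert space.
\end{remark}

We do not decide the Katok--Spatzier conjecture for Anosov $\Z^k$-actions, but the construction exposes a necessary condition for it. Hirsch \cite{Hi} proved that an Anosov diffeomorphism has no root of unity as an eigenvalue on the first cohomology, provided that the infinite cyclic covers of the manifold have finite dimensional rational homology. As far as we know, the general case is open.

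\begin{maincorollary}\label{C}
Suppose that some transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold $N$ has a root of unity as an eigenvalue on $H^1(N;\R)$. Then there is a $C^\infty$ action of $\Z^2$ on a closed manifold which has a transitive Anosov element, has no smooth rank one factor even on a finite cover, and is not topologically conjugate to an affine action on an infranilmanifold.
\end{maincorollary}

Theorem \ref{A} covers every unstable dimension $m\ge2$. The remaining case is rigid. Recall that a \textbf{Pisot number} is an algebraic integer greater than $1$ whose other conjugates lie in the open unit disc.

\begin{maintheorem}\label{D}
Let $V$ be a closed manifold or an open subset of a Banach space, and let $f,g:V\to V$ be commuting injective $C^2$ maps. Let $A$ be a basic set of $f$ with $\dim E^u=1$ and $g(A)=A$. Then either $f^ig^j$ is the identity on $A$ for some $(i,j)\in\Z^2\setminus\{0\}$, or all of the following hold:
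\begin{enumerate}
\item[(1)] $A$ contains its unstable manifolds, and the action of $f,g$ on $A$ is topologically conjugate to an affine action on a solenoid;
\item[(2)] $h_{\rm top}(f|_A)=\log\lambda$, where $\lambda$ is a Pisot number;
\item[(3)] the unstable exponent of every periodic orbit of $f$ in $A$ equals $\log\lambda$.
\end{enumerate}
\end{maintheorem}

No hyperbolicity is assumed for $g$. Solenoids other than tori do occur; see Section \ref{sub:ex}.

\section{\textbf{Twisted products}}\label{S3}

From now on $|\cdot|$ denotes the $\ell^1$ norm on Euclidean spaces. In Sections \ref{S3}--\ref{S5} we fix an integer $m\ge2$.

\subsection{Blocks}
Let $N$ be a closed manifold and $\tN$ a connected normal covering with deck group $\{D^a\}_{a\in\Z^m}\cong\Z^m$. We lift a Riemannian metric to $\tN$. Let $\varphi$ be a $C^\infty$ diffeomorphism of $\tN$ commuting with the deck group. The induced diffeomorphism of $N$ is also denoted by $\varphi$. Let $\nu$ be an ergodic $\varphi$-invariant probability measure on $N$, and $\widetilde\nu$ its lift.

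A measurable function $\psi$ on $\tN$ is \textbf{$s$-saturated} if there is a set of full $\widetilde\nu$-measure in which $\psi(x)=\psi(y)$ whenever $d(\varphi^jx,\varphi^jy)\to0$ as $j\to+\infty$. Taking $j\to-\infty$ instead defines \textbf{$u$-saturated} functions.

\begin{definition}
These data form a \textbf{block} if the following condition holds:
\begin{enumerate}
\item[(B)] every function on $\tN$ that is both $s$-saturated and $u$-saturated is constant $\widetilde\nu$-almost everywhere.
\end{enumerate}
\end{definition}

Using a partition of unity, choose a smooth map $z:\tN\to\R^m$ with $z\circ D^a=z+a$. This map is proper. The function $Z^{(t)}=z\circ\varphi^t-z$ descends to $N$, where it is the Birkhoff sum of $Z=Z^{(1)}$. The \textbf{rotation vector} of $\nu$ is $\rho(\nu)=\int Z\,d\nu$.

\subsection{Construction of the action}
Take $m$ blocks, distinguished by an index $i$. Put $C_0=\max_i\max|Z_i|$, and fix a positive integer $q$ such that
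$$\kappa:=C_0/q\le\frac1{4m}.$$
Let $\tM=\tN_1\times\cdots\times\tN_m$, and for $n\in\Z^m$ let $\Phi^n=\varphi_1^{n_1}\times\cdots\times\varphi_m^{n_m}$. For $a=(a_1,\dots,a_m)\in(\Z^m)^m$ put $s(a)=a_1+\cdots+a_m\in\Z^m$ and
\begin{equation}\label{eq:gamma}
\gamma_a=(D_1^{qa_1}\times\cdots\times D_m^{qa_m})\circ\Phi^{s(a)}.
\end{equation}
The maps $\gamma_a$ form an action of $\Gamma=\Z^{m^2}$ that commutes with every $\Phi^n$.

\begin{lemma}\label{L:proper}
The action of $\Gamma$ on $\tM$ is free, properly discontinuous and cocompact.
\end{lemma}

\begin{proof}
The map $z=(z_1,\dots,z_m):\tM\to\R^{m^2}$ is proper. Since $|Z_i^{(t)}|\le C_0|t|$, we have
$$|z(\gamma_ax)-z(x)-qa|\le C_0|s(a)|\le C_0|a|.$$
Thus $|z(\gamma_ax)-z(x)|\ge(q-C_0)|a|$, which gives the first two properties. If $a$ is a lattice point nearest to $-z(x)/q$, the same inequality gives $|z(\gamma_ax)|\le\kappa|z(x)|+qm^2$. Repeating this step, we see that every orbit meets the compact set $K=\{|z|\le3qm^2\}$.
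\end{proof}

Hence $M=\tM/\Gamma$ is a closed connected manifold. The maps $\Phi^n$ induce a $C^\infty$ action $\alpha$ of $\Z^m$ on $M$. The product measure $\widetilde\mu=\prod_i\widetilde\nu_i$ induces, after normalization, an $\alpha$-invariant probability measure $\mu$. We call $(M,\alpha,\mu)$ the \textbf{twisted product} of the blocks. Without the factor $\Phi^{s(a)}$ in \eqref{eq:gamma} it would be an ordinary product.

\subsection{The time spent in each block}
Given $x\in K$ and $n\in\Z^m$, choose $a$ with $\gamma_a\Phi^nx\in K$, taking $a=0$ if $n=0$. Put $\tau=\tau(n,x)=n+s(a)$. Then $\alpha(n)$ is represented near $x$ by
\begin{equation}\label{eq:rep}
\gamma_a\Phi^n=D_1^{qa_1}\varphi_1^{\tau_1}\times\cdots\times D_m^{qa_m}\varphi_m^{\tau_m}.
\end{equation}
The deck transformations are isometries, and near $K$ the product metric is comparable with the metric lifted from $M$. So $\alpha(n)$ distorts small distances in the $i$-th direction as $\varphi_i^{\tau_i}$ does.

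Let $R$ be the $m\times m$ matrix with columns $\rho(\nu_i)$. Then $\|R/q\|\le\kappa$, and we define
\begin{equation}\label{eq:ell}
\ell(n)=(\ell_1(n),\dots,\ell_m(n))=(I+R/q)^{-1}n.
\end{equation}

\begin{lemma}\label{L:tau}
The following hold for any choice of $a$ as above.
\begin{enumerate}
\item[(1)] There is a constant $C_1$ such that $|\tau(n,x)-n|\le2\kappa|n|+C_1$ for all $n\in\Z^m$ and $x\in K$.
\item[(2)] For $\widetilde\mu$-almost every $x\in K$ and every $n$, we have $\tau(jn,x)/j\to\ell(n)$ as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $x$ and its image under \eqref{eq:rep} lie in $K$, so $qa_i+Z_i^{(\tau_i)}(x_i)$ is bounded. Summing over $i$ gives
\begin{equation}\label{eq:tau}
\tau+\frac1q\sum_{i=1}^mZ_i^{(\tau_i)}(x_i)=n+O(1).
\end{equation}
Hence $|\tau-n|\le\kappa|\tau|+O(1)$, and (1) follows. By the ergodic theorem, $Z_i^{(t)}(x_i)=t\rho(\nu_i)+o(|t|)$ as $|t|\to\infty$ for almost every $x_i$. Since $\tau(jn,x)=O(j)$, equation \eqref{eq:tau} becomes $(I+R/q)\tau(jn,x)=jn+o(j)$. This is (2).
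\end{proof}

In particular, the Lyapunov exponents of $\alpha(n)$ are the numbers $\ell_i(n)\chi$, where $\chi$ is an exponent of $(\varphi_i,\nu_i)$.

\section{\textbf{Mixing and measure theoretic entropy}}\label{S4}

\subsection{Mixing}
Let $U_n\psi=\psi\circ\alpha(n)$ on $L^2(\mu)$. We identify functions on $M$ with $\Gamma$-invariant functions on $\tM$.

\begin{lemma}\label{L:hopf}
Let $n^{(j)}\to\infty$ be a sequence whose $i$-th coordinate has constant sign and satisfies $|n^{(j)}_i|\ge|n^{(j)}|/m$. Suppose that $U_{n^{(j)}}\to T$ in the weak operator topology. Then, for every $\psi\in L^2(\mu)$, the function $T\psi$ does not depend on $x_i$.
\end{lemma}

\begin{proof}
We treat the positive sign; for the negative sign exchange $s$ and $u$. Call $x,y\in\tM$ an $s$-pair if they differ only in the $i$-th coordinate and $d(\varphi_i^tx_i,\varphi_i^ty_i)\to0$ as $t\to+\infty$. This relation is $\Gamma$-invariant. Let $\mathcal H^s\subset L^2(\mu)$ consist of the functions that take equal values on all $s$-pairs in some set of full measure. It is a closed subspace. Define $\mathcal H^u$ in the same way, with $t\to-\infty$.

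Since $2\kappa\le1/(2m)$, Lemma \ref{L:tau}(1) gives $\tau_i(n^{(j)},x)\to+\infty$ for every $x\in K$. By \eqref{eq:rep}, if $\psi$ is continuous, then $U_{n^{(j)}}\psi(x)-U_{n^{(j)}}\psi(y)\to0$ for every $s$-pair. By the Banach--Saks theorem, $T\psi$ is the almost everywhere limit of certain Ces\`aro means of a subsequence of $U_{n^{(j)}}\psi$. Therefore $T\psi\in\mathcal H^s$, and by density the range of $T$ lies in $\mathcal H^s$. Since $U_{-n^{(j)}}\to T^*$, the range of $T^*$ lies in $\mathcal H^u$.

The operator $T$ belongs to the abelian von Neumann algebra generated by the $U_n$, so it is normal. Thus the ranges of $T$ and $T^*$ have the same closure, and $T\psi\in\mathcal H^s\cap\mathcal H^u$. Fubini's theorem and condition (B) complete the proof.
\end{proof}

\begin{proposition}\label{P:mix}
Every twisted product is mixing.
\end{proposition}

\begin{proof}
Any sequence tending to infinity has a subsequence as in Lemma \ref{L:hopf}, for some $i$. So it suffices to show that $\psi'=T\psi$ is constant; the constant is then $\int\psi\,d\mu$.

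Since $\psi'$ does not depend on $x_i$, it is invariant under the deck group of the $i$-th block. It is also invariant under $D_i^{qb}\Phi^b\in\Gamma$ for every $b\in\Z^m$. Hence it is invariant under every $\Phi^b$, that is, $U_b\psi'=\psi'$. Now apply Lemma \ref{L:hopf} to $\psi'$ and to a subsequence of $(je_l)_{j\ge1}$, for each basis vector $e_l$. It follows that $\psi'$ depends on no coordinate.
\end{proof}

\begin{corollary}\label{C:hyp}
Suppose that the support of each $\nu_i$ is a hyperbolic attractor of $\varphi_i$. If $\min_in_i>2\kappa|n|$, then the support $A$ of $\mu$ is a hyperbolic attractor of $\alpha(n)$, with $E^u=\bigoplus_iE^u_i$ and $E^s=\bigoplus_iE^s_i$.
\end{corollary}

\begin{proof}
By Lemma \ref{L:tau}(1) there is $c>0$ with $\tau_i(jn,x)\ge cj-C_1$ for all $i$, all $j\ge0$ and all $x\in K$. By \eqref{eq:rep}, the splitting is uniformly hyperbolic and $A$ uniformly attracts a neighborhood. Topological mixing follows from Proposition \ref{P:mix}.
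\end{proof}

\subsection{The entropy formula}

\begin{proposition}\label{P:ent}
Let $h_i=h_{\nu_i}(\varphi_i)$. Then, for every $n\in\Z^m$,
$$h_\mu(\alpha(n))=\sum_{i=1}^mh_i\,|\ell_i(n)|.$$
\end{proposition}

\begin{proof}
Let $n\ne0$, so that $\alpha(n)$ is ergodic. We compare Bowen balls and use the Brin--Katok formula \cite{BK}. For $x\in K$ and small $\varepsilon$, let $B(x,J,\varepsilon)$ be the Bowen ball of $\alpha(n)$ for the times $0,\dots,J$, lifted to a neighborhood of $x$. For an integer interval $I\ni0$, put
$$B_i(x_i,I,\varepsilon)=\{y\in\tN_i:d(\varphi_i^tx_i,\varphi_i^ty)<\varepsilon\text{ for all }t\in I\}.$$
For small $\varepsilon$ this set projects bijectively onto the corresponding Bowen ball in $N_i$. Let $I_i=I_i(x,J)$ be the smallest interval containing $\tau_i(jn,x)$ for $0\le j\le J$.

We claim that for every small $\varepsilon$ there is $\varepsilon'>0$, independent of $x$ and $J$, such that
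\begin{equation}\label{eq:balls}
\prod_iB_i(x_i,I_i,\varepsilon')\subset B(x,J,\varepsilon)
\quad\text{and}\quad
B(x,J,\varepsilon')\subset\prod_iB_i(x_i,I_i,\varepsilon).
\end{equation}
The first inclusion follows from \eqref{eq:rep}. For the second, let $G_j$ be the map \eqref{eq:rep} that represents $\alpha(jn)$ at $x$. Each $G_{j+1}G_j^{-1}$ has the form $\gamma_a\Phi^n$ and sends a point of $K$ into $K$. By Lemma \ref{L:proper}, only finitely many such maps exist. Hence, if $y\in B(x,J,\varepsilon')$ and $\varepsilon'$ is small, induction shows that $G_jy$ is the lift of $\alpha(jn)y$ close to $G_jx$. So the orbits of $x_i$ and $y_i$ are close at the times $\tau_i(jn,x)$. By the same finiteness, these times have bounded gaps. Uniform continuity now gives the claim.

Fix $\delta>0$. By Lemma \ref{L:tau}(2), for almost every $x$ and all large $J$, the endpoints of $I_i$ are within $\delta J$ of $0$ and $\ell_i(n)J$. So $I_i$ lies between two intervals that do not depend on $x$ and have lengths $(|\ell_i(n)|+O(\delta))J$. Apply the Brin--Katok formula for $\varphi_i$ to these intervals, using the invariance of $\nu_i$. We find that
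$$-\frac1J\log\widetilde\nu_i\big(B_i(x_i,I_i,\varepsilon)\big)\longrightarrow h_i|\ell_i(n)|$$
in measure on $K$, as $J\to\infty$ and then $\varepsilon\to0$. Since $\widetilde\mu$ is a product, \eqref{eq:balls} and the Brin--Katok formula for $\alpha(n)$ give the result.
\end{proof}

\section{\textbf{Examples of blocks}}\label{S5}

By Thurston \cite{Th}, a closed orientable surface $S$ of genus $m$ has a pseudo-Anosov homeomorphism that acts trivially on $H_1(S;\Z)$. Fix a surjection $H_1(S;\Z)\to\Z^m$, and let $\widetilde S$ be the corresponding cover. Every diffeomorphism acting trivially on $H_1(S;\Z)$ has a lift to $\widetilde S$ that commutes with the deck group.

\subsection{Hyperbolic attractors}
We call a metric space \textbf{chain connected} if, for every $\varepsilon>0$, any two points are joined by a finite chain with steps shorter than $\varepsilon$. A \textbf{Gibbs measure} on a basic set is the equilibrium state of a H\"older potential.

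\begin{lemma}\label{L:gibbs}
Let $\Lambda\subset N$ be a basic set of $\varphi$ whose preimage $\widetilde\Lambda\subset\tN$ is chain connected. Then every Gibbs measure on $\Lambda$ satisfies (B).
\end{lemma}

\begin{proof}
A Gibbs measure has support $\Lambda$. On each small rectangle it is equivalent to the product of a measure on the stable side and a measure on the unstable side \cite{Le}. By Fubini's theorem, a function that is $s$-saturated and $u$-saturated is almost everywhere constant on each lifted rectangle. Hence it is almost everywhere constant on every ball in $\widetilde\Lambda$ of some fixed radius $r$. Two such balls whose centers are less than $r$ apart overlap in positive measure. By chain connectedness, all the constants agree.
\end{proof}

Apply Smale's DA construction at the singularities of the pseudo-Anosov map (see, e.g., \cite[Chapter 8]{BL}). It gives an isotopic $C^\infty$ diffeomorphism $\varphi$ of $S$ whose nonwandering set consists of finitely many periodic sources and one hyperbolic attractor $\Lambda$, with $\dim E^u=1$.

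The set $\widetilde\Lambda$ is chain connected. Indeed, $\Lambda$ is the decreasing intersection of the sets $\varphi^jS_0$, where $S_0$ is the complement of small disjoint discs around the sources. The preimage of $S_0$ in $\widetilde S$ is connected, because $\pi_1(S_0)\to\pi_1(S)$ is onto. Its iterates are therefore connected sets that contain $\widetilde\Lambda$ and lie in arbitrarily small uniform neighborhoods of $\widetilde\Lambda$.

So every Gibbs measure on $\Lambda$ gives a block. We need to prescribe its entropy and its rotation vector independently; compare \cite{KW}.

\begin{lemma}\label{L:prescribe}
There are an open ball $O\subset\R^m$ and $\delta_0>0$ with the following property. For all $\rho\in O$ and $0<\delta<\delta_0$, some Gibbs measure on $\Lambda$ has rotation vector $\rho$ and entropy $\delta$.
\end{lemma}

\begin{proof}
First, for $t\ne0$ the function $\langle t,Z\rangle$ is not cohomologous to a constant on $\Lambda$. Suppose that $\langle t,Z\rangle=c+v\circ\varphi-v$ with $v$ continuous. Then $\psi=\langle t,z\rangle-v$ is uniformly continuous on $\widetilde\Lambda$ and satisfies $\psi\circ\varphi=\psi+c$. So $\psi$ is $s$-saturated and $u$-saturated. It is also unbounded, which contradicts (B).

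By the Liv\v sic theorem, the rotation vectors of periodic orbits lie in no affine hyperplane. Choose a finite union $Q$ of periodic orbits, and a ball $O$ whose closure lies in the interior of the convex hull of their rotation vectors. Let $G=d(\cdot,Q)$, and let $P$ denote the pressure on $\Lambda$. For $\beta\ge0$ and $\rho\in\overline O$, consider the function
$$t\longmapsto P(\langle t,Z\rangle-\beta G)-\langle t,\rho\rangle.$$
It is analytic and strictly convex \cite{Ru}, and at $t=0$ it is at most $h_{\rm top}(\varphi|_\Lambda)$. Testing the variational principle on the orbits in $Q$ shows that it is at least $c'|t|$, with $c'>0$ independent of $\beta$ and $\rho$. It therefore has a unique minimum point, which depends continuously on $(\beta,\rho)$.

The corresponding Gibbs measure $\nu_{\beta,\rho}$ has rotation vector $\rho$, and the minimum value is
$$h_{\nu_{\beta,\rho}}(\varphi)-\beta\int G\,d\nu_{\beta,\rho}\ge0.$$
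Hence, as $\beta\to\infty$, every limit of $\nu_{\beta,\rho}$ is supported on $Q$. By upper semicontinuity, the entropy tends to $0$. The entropy is continuous in $(\beta,\rho)$ and positive at $\beta=0$. Taking $\delta_0=\min_{\rho\in\overline O}h_{\nu_{0,\rho}}(\varphi)$ proves the lemma.
\end{proof}

\subsection{Area preserving blocks}
By Gerber and Katok \cite{GK}, every pseudo-Anosov homeomorphism is topologically conjugate to a $C^\infty$ diffeomorphism that is Bernoulli with respect to a smooth area. Let $\varphi$ be such a model of Thurston's map. It acts trivially on homology, and its exponents are nonzero by Ruelle's inequality.

\begin{lemma}\label{L:area}
The area satisfies (B) on $\widetilde S$.
\end{lemma}

\begin{proof}
By the absolute continuity of local Pesin manifolds and the Hopf argument \cite{Pe}, almost every point of $\widetilde S$ lies in a set of positive area on which every $s$-saturated and $u$-saturated function is almost everywhere constant. So the $\sigma$-algebra of sets saturated in both directions is purely atomic. Its atoms are permuted by $\varphi$ and by the deck group.

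The deck orbits of the atoms project to a countable partition of $S$ that is permuted by $\varphi$. Since all powers of $\varphi$ are ergodic on $S$, there is only one orbit. Thus the set of atoms is $\Z^m/H$ for a subgroup $H$, and $\varphi$ acts on it by a translation.

Suppose that $H\ne\Z^m$, and choose a proper subgroup $H'\supset H$ of finite index. On the closed connected surface $\widetilde S/H'$, some power of $\varphi$ is then not ergodic. The ergodic components of the area give it at least two SRB measures. But this power is conjugate to a pseudo-Anosov map, and so it is transitive. A transitive $C^2$ surface diffeomorphism has at most one SRB measure \cite{RRTU}. This contradiction shows that there is a single atom.
\end{proof}

\section{\textbf{Proofs of Theorem \ref{A}, Theorem \ref{B} and Corollary \ref{C}}}\label{S6}

\begin{proof}[Proof of Theorem \ref{A}]
Let $L$ be the $m\times k$ matrix with rows $L_i$; it has rank $k$. Choose $n_0$ with all $L_i(n_0)\ne0$. After changing the signs of some rows, we may assume that all $L_i(n_0)>0$.

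We use $m$ copies of the DA diffeomorphism of Section \ref{S5}. Take $q$ so large that $\kappa\le1/(4m)$ and the open convex cone
$$\mathcal C=\{n\in\R^k:\min_iL_i(n)>4\kappa|Ln|\}$$
contains $n_0$. This determines the manifold $M$ and the twisted $\Z^m$-action, which we denote here by $\alpha_0$. Neither depends on the measures, which we choose next.

Let $O$ and $\delta_0$ be as in Lemma \ref{L:prescribe}, and let $R_0$ be the matrix whose columns all equal the center of $O$. Add columns to $L$ to obtain an invertible $m\times m$ matrix $\overline L$. For small $\delta\in(0,\delta_0)$, round the entries of $\delta^{-1}(I+R_0/q)\overline L$ to obtain an integer matrix $\overline B$. Define $R$ by
\begin{equation}\label{eq:R}
I+R/q=\delta\,\overline B\,\overline L^{-1}.
\end{equation}
As $\delta\to0$ we have $R\to R_0$. Fix $\delta$ so that all columns of $R$ lie in $O$. Let $\nu_i$ be a Gibbs measure with entropy $\delta$ whose rotation vector is the $i$-th column of $R$. Let $\mu$ be the measure of the twisted product, and $A$ its support.

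By \eqref{eq:R}, $\overline B$ is invertible. Its first $k$ columns give an injective map $B:\Z^k\to\Z^m$, and we put $\alpha(n)=\alpha_0(Bn)$. This action is mixing by Proposition \ref{P:mix}. By \eqref{eq:ell} and \eqref{eq:R} we have $\ell(Bn)=\delta^{-1}Ln$. Proposition \ref{P:ent} therefore gives
$$h_\mu(\alpha(n))=\sum_{i=1}^m\delta\,|\ell_i(Bn)|=\sum_{i=1}^m|L_i(n)|.$$
This is (2). If $L$ is perturbed slightly while $\overline B$ and $\delta$ are kept fixed, the columns of $R$ in \eqref{eq:R} remain in $O$. This proves (3).

It remains to arrange (1). We have $|\delta Bn-Ln|\le\kappa|Ln|$. For $n\in\mathcal C\cap\Z^k$ it follows that
$$\delta\min_i(Bn)_i>3\kappa|Ln|\ge2\kappa\delta|Bn|.$$
By Corollary \ref{C:hyp}, $A$ is a hyperbolic attractor of all these $\alpha(n)$, with the same splitting. The cone $\mathcal C$ contains a basis of $\Z^k$: complete a primitive vector $v\in\mathcal C$ to a basis, and add a large multiple of $v$ to the other basis vectors. The corresponding elements of $\alpha$ are the generators $f_1,\dots,f_k$. Thus in the statement $\Z^k$ is identified with the group generated by the $f_j$ by means of this basis.
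\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $m=k$. In both cases we let the first block vary along a path $s\in[0,1]$ on which its entropy $h_1(s)$ and its rotation vector are continuous, and $h_1(s)$ is not constant.

For (1), use the DA attractor with its SRB measure, which is a Gibbs measure. By \cite{HJJ}, there is a path of $C^\infty$ diffeomorphisms along which the attractor persists and its SRB entropy is not constant. The SRB measure and its entropy vary continuously along the path. The conjugacies given by structural stability lift to the cover, so $\widetilde\Lambda$ remains chain connected and Lemma \ref{L:gibbs} applies. For large $q$, Corollary \ref{C:hyp} gives a common hyperbolic attractor for a basis of $\Z^k$. Its unstable manifolds are locally products of those of the blocks, so $\mu$ is its SRB measure.

For (2), use the block of Lemma \ref{L:area}, and multiply the first copy by an area preserving Anosov diffeomorphism $T_s$ of $\T^2$. Condition (B) holds on $\widetilde S\times\T^2$ by Fubini's theorem. Let $T_0$ be linear, and let the perturbation change the multiplier of exactly one of two chosen periodic orbits. Then the area has maximal entropy for $T_0$ but not for $T_1$, so $h_1(s)$ is not constant. The measure $\mu$ is a smooth volume on a manifold of dimension $2k+2$. It is hyperbolic, because all $\ell_i(1,\dots,1)$ are nonzero for large $q$.

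In both cases $\mu$ is mixing and its entropy function is a norm, by Propositions \ref{P:mix} and \ref{P:ent}. Since $|\ell(e_1)-e_1|\le2\kappa$, we have
$$|h_\mu(\alpha(e_1))-h_1(s)|\le2\kappa\max_ih_i.$$
For large $q$, the continuous function $s\mapsto h_\mu(\alpha(e_1))$ is therefore not constant. Choose $s$ for which it is the logarithm of a transcendental number. The resulting action is not isomorphic to an algebraic one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Some power $\varphi$ of the diffeomorphism fixes a primitive class in $H^1(N;\Z)$. So $\varphi$ lifts to a connected infinite cyclic cover $\tN$ and commutes with the deck group. By Lemma \ref{L:gibbs}, the map $\varphi\times\varphi$ on $\tN\times\tN$, with the measure of maximal entropy, is a block with $m=2$. Form the twisted product of two copies. For large $q$, the element $\alpha(1,1)$ is a transitive Anosov diffeomorphism of $M$, by Corollary \ref{C:hyp}.

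A smooth rank one factor of a connected finite cover would give a nonconstant continuous function on the cover, invariant under a lift of some $\alpha(n)$ with $n\ne0$. The elementary symmetric functions of its values on the fibers are $\alpha(n)$-invariant functions on $M$. They are constant by Proposition \ref{P:mix}. So the function takes finitely many values, which is a contradiction.

Finally, $\tM$ is connected, so $H^1(\Gamma;\Q)$ embeds in $H^1(M;\Q)$. These classes are fixed by $\alpha$, because the lifts $\Phi^n$ commute with $\Gamma$. They remain nonzero on finite covers. An expansive affine map of a nilmanifold is hyperbolic and fixes no nonzero class in $H^1$. Hence the action is not conjugate to an affine action on an infranilmanifold.
\end{proof}

\section{\textbf{Proof of Theorem \ref{D}}}\label{S7}

Write $\alpha(n)=f^{n_1}g^{n_2}$ on $A$. Throughout the proof we assume that $\alpha(n)$ is not the identity for any $n\ne0$.

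\subsection{Unstable manifolds}
Let $p\in A$ be any periodic point of $f$. There are finitely many points of each period, so $f^l$ and $g^l$ fix $p$ for some $l\ge1$. Linearizing $f^l$ on the unstable curve gives an injective $C^1$ parametrization $H:\R\to W^u(p)$ with $f^lH(t)=H(b_1t)$. The germ of $H^{-1}g^lH$ at $0$ is $C^1$ and commutes with $t\mapsto b_1t$, so it is linear. Hence $g^lH(t)=H(b_2t)$ for all $t$, and $b_2\ne0$ by injectivity. Doubling $l$, we may assume that $b_1,b_2>0$.

\begin{lemma}\label{L:leaves}
The numbers $b_1,b_2$ are multiplicatively independent, and $A$ contains the unstable manifolds of its points.
\end{lemma}

\begin{proof}
The set $W^u(p)\cap A$ is dense in $A$. A relation $b_1^{n_1}b_2^{n_2}=1$ would therefore make $\alpha(ln)$ the identity. So $b_1,b_2$ generate a dense subgroup of $\R_{>0}$.

The closed set $H^{-1}(A)$ is invariant under this group, since $f$ and $g$ are injective and map $A$ onto itself. Thus it contains the half-line through each of its nonzero points. In particular, $A$ contains an unstable arc around a homoclinic point of $p$. The iterates of this arc accumulate on the whole local unstable manifold of $p$, so $H^{-1}(A)=\R$. The lemma follows from the density of $W^u(p)$ and the continuity of local unstable manifolds.
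\end{proof}

\subsection{The unstable flow}
A mixing Smale space carries a family of measures on its unstable sets that is invariant under stable holonomy. This family is unique up to a scalar, its members have full support and no atoms, and $f$ expands it by $\lambda=e^{h_{\rm top}(f|_A)}$; see \cite{BM} and \cite[Chapter 7]{Ru}. By Lemma \ref{L:leaves} it defines a length on unstable curves, which we call the Margulis length.

By uniqueness, $\alpha(n)$ multiplies this length by a number $\lambda(n)$. The homomorphism $n\mapsto\lambda(n)$ is injective. Indeed, if $\lambda(n)=1$, then $t\mapsto b_1^{n_1}b_2^{n_2}t$ preserves the length of arcs with endpoint $0$, and so $n=0$.

Let $\hA$ be the double cover of $A$ given by the orientations of $E^u$, and let $\iota$ be its deck involution. The action $\alpha$ lifts to $\hA$ and commutes with $\iota$. Moving along oriented unstable curves with unit speed in the Margulis length defines a continuous flow $u_t$ on $\hA$, with
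$$\alpha(n)u_t=u_{\lambda(n)t}\,\alpha(n),\qquad \iota u_t=u_{-t}\,\iota.$$

Choose an $\iota$-invariant metric $d\le1$ on $\hA$ that is locally the lift of the metric of $A$. Let $\theta\in(0,1)$ be a contraction rate of $f$ on local stable manifolds, and put
$$d^s(x,y)=\sup_{j\ge0}\theta^{-j}d(f^jx,f^jy)\in[0,\infty].$$
This function satisfies the triangle inequality, and $d^s(fx,fy)\le\theta\,d^s(x,y)$.

\begin{lemma}\label{L:ds}
There are constants $\varepsilon,\varepsilon_1,\delta>0$ and $C_2>1$ such that:
\begin{enumerate}
\item[(1)] if $d^s(x,y)\le1$, then $d^s(\alpha(n)x,\alpha(n)y)\le C_2^{|n|}$ for every $n\in\Z^2$;
\item[(2)] if $y\in W^s_\varepsilon(x)$ and $|t|\le\delta$, then $d^s(u_tx,u_ty)\le1$;
\item[(3)] if $J\in\N$ and $0<|r|\le\delta\lambda^{-J}$, then $d^s(x,u_rx)\ge\varepsilon_1\theta^{-J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the stable manifold theorem, $d^s(x,y)\le1$ whenever the forward orbits of $x$ and $y$ stay sufficiently close. By uniform continuity, there is therefore $j_0$ such that each of the maps $f^{j_0\pm1}$ and $f^{j_0}g^{\pm1}$ preserves the relation $d^s\le1$. Then $f^{j_0|n|}\alpha(n)$ preserves it too. Since $d\le1$, this gives (1) with $C_2=\theta^{-j_0}$.

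Statement (2) holds because local stable holonomy preserves orientation and Margulis length.

For (3), choose $j\ge J$ with $\delta/\lambda<\lambda^j|r|\le\delta$. By compactness, $d(y,u_ty)$ is bounded below by some $\varepsilon_1>0$ for $\delta/\lambda\le|t|\le\delta$. Apply this to $y=f^jx$.
\end{proof}

\subsection{Global stable holonomies}
Fix a lift $\hat p$ of $p$. The group $\Sigma=l\Z^2$ fixes $\hat p$ and $\iota\hat p$. Write $\Delta(t,t')=d^s(u_t\hat p,u_{t'}\hat p)$.

A homoclinic point of $p$ gives $w\ne0$ and $p'\in\{\hat p,\iota\hat p\}$ with $u_wp'\in W^s_\varepsilon(\hat p)$. Let $n\in\Sigma$ and $a=\lambda(n)\ge1$. By (1) and (2) of Lemma \ref{L:ds}, we have $d^s(u_t\hat p,u_{t+aw}p')\le C_2^{|n|}$ for $|t|\le\delta$. Use this once for $a$ and once for $b=\lambda(n')\ge1$, where $n'\in\Sigma$. With $r=(a-b)w$, the triangle inequality gives
\begin{equation}\label{eq:small}
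\Delta(t,t+r)\le C_2^{|n|}+C_2^{|n'|}\quad\text{whenever }|t|,|t+r|\le\delta.
\end{equation}
So there are many small translations that are stable holonomies on one fixed interval. The next lemma shows that there are too many of them to be independent.

\begin{lemma}\label{L:relation}
There are numbers $c_1,\dots,c_e\in\lambda(\Sigma)$, all greater than $1$, and signs $\sigma_i$ such that $\sum_i\sigma_ic_i=1$.
\end{lemma}

\begin{proof}
There is $c>0$ with the following property. For every large $W$, and every $T$ large in terms of $W$, at least $cWT$ elements $n\in\Sigma$ satisfy $|n|\le T$ and $0\le\log\lambda(n)\le W$. Their values $\lambda(n)$ are distinct. Group these values into disjoint consecutive pairs $a_i'<a_i$, and put $r_i=(a_i-a_i')w$. Then $\sum_i|r_i|\le e^W|w|$. Discard the pairs with $|r_i|>\delta/2$; their number is bounded in terms of $W$. For large $T$, the number $F$ of remaining pairs satisfies $cWT/3\le F=O(T^2)$.

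Among the $2^F$ subset sums of the $r_i$, two differ by at most $e^W|w|/(2^F-1)$. Their difference is $r=\sum_i\epsilon_ir_i$, with $\epsilon_i\in\{0,\pm1\}$ not all zero. For large $T$ we have $|r|\le\delta/2$. The terms can then be ordered so that all partial sums lie in $[-\delta,\delta]$: at each step, add a term of sign opposite to the current sum if one remains. By \eqref{eq:small},
$$\Delta(0,r)\le2F\,C_2^{T}.$$
If $r\ne0$, Lemma \ref{L:ds}(3) gives
$$\log\Delta(0,r)\ge\frac{|\log\theta|\log2}{\log\lambda}\,F-C(W),$$
where $C(W)$ does not depend on $T$. For a sufficiently large fixed $W$, these two bounds are incompatible as $T\to\infty$.

Hence $r=0$, that is, $\sum_i\epsilon_i(a_i-a_i')=0$. The numbers occurring in this relation are distinct and have coefficients $\pm1$. Dividing by the smallest of them proves the lemma.
\end{proof}

This relation expresses a translation through its own dilates, which are holonomies on larger intervals.

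\begin{lemma}\label{L:global}
There are $r>0$ and $C_3$ such that $d(x,u_{\lambda^jr}x)\le C_3\theta^j$ for all $x\in\hA$ and $j\ge0$.
\end{lemma}

\begin{proof}
Put $c_*=\min_ic_i>1$ and $c^*=\sum_ic_i$. Since $\lambda(\Sigma)$ is dense in $\R_{>0}$, we can choose $r=(a-b)w>0$ as in \eqref{eq:small} with $r\le\delta/2$ and $c^*r\le(c_*-1)\delta/4$.

Call $Y>0$ good if $\sup_{|t|\le Y}\Delta(t,t+r)<\infty$. By \eqref{eq:small}, $\delta/2$ is good. Suppose that $Y\ge\delta/2$ is good. Each $\alpha(n)$ takes $d^s$-bounded sets of pairs to $d^s$-bounded sets, as one sees by first applying a power of $f$ and then Lemma \ref{L:ds}(1). Hence $\Delta(t,t+c_ir)$ is bounded for $|t|\le c_*Y$ and all $i$.

If $|t|\le c_*Y-c^*r$, the steps $\sigma_ic_ir$ lead from $t$ to $t+r$ without leaving $[-c_*Y,c_*Y]$. So $c_*Y-c^*r$ is good. This number is at least $Y+(c_*-1)\delta/4$, and therefore every $Y$ is good. By symmetry, $d^s(u_t\iota\hat p,u_{t+r}\iota\hat p)$ is also bounded on bounded intervals.

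By density, compactness and the local product structure, a bounded piece of the $u$-orbits of $\hat p$ and $\iota\hat p$ meets $W^s_\varepsilon(x)$ for every $x\in\hA$. Lemma \ref{L:ds}(2) and the triangle inequality now give $d^s(x,u_rx)\le C_3$ for all $x$. Applying this to $f^{-j}x$ proves the lemma.
\end{proof}

\subsection{Proof of the first statement}
Fix $J\in\N$. By the greedy algorithm, every $t\ge0$ can be written as
$$t=t'+\sum_{j\ge J}k_j\lambda^jr,\qquad0\le t'<\lambda^Jr,$$
with integers $0\le k_j<\lambda$, finitely many of them nonzero. By Lemma \ref{L:global}, the uniform distance between $u_t$ and $u_{t'}$ is at most $\lambda C_3\theta^J/(1-\theta)$. Negative $t$ are treated in the same way. Hence $\{u_t\}$ is totally bounded in the uniform metric, and the flow is equicontinuous.

The orbit closure $X$ of $\hat p$ is therefore a compact connected abelian group, with neutral element $\hat p$ and dense one-parameter subgroup $\omega(t)=u_t\hat p$. The minimal sets $X$ and $\iota X$ cover $\hA$, and they are equal or disjoint. If they were equal, the relation $\iota u_t=u_{-t}\iota$ would give $\iota(x)=\iota(0)-x$ on $X$. Since $X$ is divisible, $\iota$ would have a fixed point, which is impossible. So $X$ projects homeomorphically onto $A$.

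In this group structure, $\alpha(n)\omega(t)=\alpha(n)(0)+\omega(\pm\lambda(n)t)$. By continuity, $\alpha(n)$ is affine. The dimension of $A$ is finite because $f|_A$ is expansive \cite{Ma}. Together with Lemma \ref{L:leaves}, this proves (1).

\subsection{Proof of the second and third statements}
A nontrivial character of $X$ sends $\omega(t)$ to $e^{2\pi i\xi t}$ for some $\xi\ne0$. By Lemma \ref{L:global}, if $J$ is large, then every finite sum of distinct numbers $\xi r\lambda^j$ with $j\ge J$ is within $1/10$ of an integer. Let $\eta_j$ be the signed distance from $\xi r\lambda^j$ to the nearest integer. Adding the positive $\eta_j$ one at a time, we see that their sum never exceeds $1/10$. The same holds for the absolute values of the negative ones. Thus $\sum_j\eta_j^2<\infty$. By Pisot's theorem \cite[Chapter I]{Sa}, this implies that $\lambda$ is a Pisot number, which is (2).

Let $\mathcal L(t)$ be the Margulis length of the arc from $p$ to $H(t)$. It is monotone on each half-line, and $\mathcal L(b_1^{n_1}b_2^{n_2}t)=\lambda(ln)\mathcal L(t)$. Since the multipliers are dense, $\mathcal L(t)$ is a constant times a power of $|t|$ on each half-line. So near a homoclinic point $H(t_0)$, with $t_0\ne0$, Margulis length is comparable with length in the parameter $t$.

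The $f^l$-orbit of $H(t_0)$ converges to $p$ exponentially. By bounded distortion, for a small fixed $\varepsilon_2>0$, the arc $H([t_0,t_0+\varepsilon_2b_1^{-j}])$ is mapped by $f^{lj}$ to a local unstable arc whose size is bounded above and below independently of $j$. Its Margulis length is therefore comparable with $\lambda^{-lj}$. Hence $b_1=\lambda^l$. Since $p$ was arbitrary, this proves (3) and completes the proof of Theorem \ref{D}.\qed

\subsection{A solenoid in Hilbert space}\label{sub:ex}
Let $I=\{n\in\Z^2:\min(n_1,n_2)<0\}$. For $n\in I$ put
$$\Psi(n)=|n_1-n_2|-2\min(n_1,n_2),\qquad w_n=\exp(-e^{\Psi(n)}).$$
To a point $(x,v)\in\T\times\ell^2(I;\mathbb C)$ associate the array $(y_n)_{n\in\Z^2}$ with $y_n=v_n/w_n$ for $n\in I$ and $y_n=\exp(2\pi i\,2^{n_1}3^{n_2}x)$ for $n\notin I$. Let $f$ and $g$ shift this array by $b=(2,1)$ and $b=(1,2)$ respectively:
$$(x,v)\longmapsto\big(2^{b_1}3^{b_2}x,\ (w_ny_{n+b})_{n\in I}\big).$$

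These maps commute. They are $C^\infty$, because $\Psi(n)\ge\max(|n_1|,|n_2|)$ and so the weights decay doubly exponentially. Since $\Psi(n+b)\le\Psi(n)-1$, their linear parts in $v$ are compact contractions. The maps and their derivatives are injective, because $I+b\supset I\cup\{0\}$.

The common attractor consists of the arrays with $|y_n|=1$, $y_{n+(1,0)}=y_n^2$ and $y_{n+(0,1)}=y_n^3$. It is hyperbolic with $\dim E^u=1$. As a group it is the dual of $\Z[1/6]$, on which $f$ and $g$ act as multiplication by $12$ and $18$. So the solenoid in Theorem \ref{D} need not be a torus.

\end{document}
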